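# One bit can double capacity: the strong converse and edge removal fail for discrete memoryless networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct stationary memoryless networks with finite alphabets and no cost constraints that violate the strong converse under the average-error criterion. In the same networks, one extra bit, sent once in the entire block, increases the capacity. For a source, two relays and a destination, the $\varepsilon$-capacity can be arbitrarily close to $C/(1-\varepsilon)$, and $b$ extra bits can multiply the capacity $C$ by a factor arbitrarily close to $2^b$. Both factors are optimal. The strong converse and edge removal already fail for the two-user multiple-access channel with generalized feedback.

## 1. Introduction

We answer two general questions about discrete memoryless networks in the negative.

1. **Strong converse.** Must the error probability tend to one at every rate outside the capacity region?
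2. **Edge removal.** Must a link of vanishing rate have a vanishing effect on the capacity region?

### Previous results

The strong converse holds for point-to-point channels (Wolfowitz [3]), multiple-access channels (Dueck, Ahlswede [4]), and networks whose cut-set bound is tight (Fong and Tan [5]). Kosut and Kliewer [6] prove it for broadcast channels and for interference channels with strong interference. In 2026 it was proved for general point-to-point quantum channels [11].

The edge removal problem is due to Ho, Effros and Jalali [7]. Kosut and Kliewer [6] formulated three strong converse properties and four edge removal properties for general networks. They showed that, for discrete memoryless networks, the exponentially strong converse is equivalent to their weak edge removal property. Langberg and Effros [10] proved that in undirected noiseless networks, removing an edge of capacity $\lambda$ costs $O(\lambda)$ in rate.

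The strongest negative results concern *maximal* error. Noorzad, Effros and Langberg [8] found a network whose maximal-error sum capacity is discontinuous in its edge capacities, and left the corresponding average-error question open. In [9] they showed that a constant number of bits can increase a maximal-error capacity. For *average* error, they showed that a cooperation link of rate $\delta$ can give a gain of order $\sqrt\delta$ on a multiple-access channel, but that the gain there always tends to zero with $\delta$.

To my knowledge, no discrete memoryless network was known to give a negative answer to either question under average error.

### Model

We use the standard model [6, 18]. Each node has finite input and output alphabets. A fixed transition law produces all outputs from the current inputs. A node's input is a function of its own message and its earlier outputs. Messages are independent and uniform. Logarithms are binary, and $[k]=\{1,\dots,k\}$.

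All our networks have one destination $D$, which has no channel input and decodes every message. We use two types.

- A **two-relay network** has relays $A,B$ and a source $S$. The source holds the only message and has no channel output.
- A **multiple-access channel (MAC) with generalized feedback** has encoders $A,B$, each with its own message and its own channel output.

"Rate" means sum rate. Let $C_\varepsilon$ be the supremum of rates achievable with average error at most $\varepsilon$ for all large blocklengths. The capacity is $C=\lim_{\varepsilon\downarrow0}C_\varepsilon$. Let $C^{[m]}$ be the capacity when $A$ may also send $B$ one symbol from $[m]$, once in the whole block, at a time fixed by the code.

### Results

**Theorem 1.** For every $\eta\in(0,1)$ there is a two-relay network with $C>0$ such that
$$
(1-\eta)\frac{C}{1-\varepsilon}\le C_\varepsilon\le\frac{C}{1-\varepsilon}\qquad\text{for all }0<\varepsilon\le1-\eta,
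$$
$$
(1-\eta)\,mC\le C^{[m]}\le mC\qquad\text{for all integers }2\le m\le1/\eta .
$$
The upper bounds hold for every network of either type.

**Theorem 2.** For every $\varepsilon\in(0,1)$, some two-user MAC with generalized feedback has $C_\varepsilon>C$. For every $\eta>0$, some such MAC has $C>0$ and
$$
C_{1/2}\ge(2-\eta)C,\qquad C^{[2]}\ge(2-\eta)C .
$$

**Corollary 3.** There is a two-relay network with $C\le14$, $C_{1/2}\ge15$ and $C^{[2]}\ge15$. It violates all three strong converse properties and all four edge removal properties of [6]. Moreover, for fixed finite alphabets, network capacity need not be continuous in the transition law.

### The idea

Hamad, Wigger and Sarkiss [1], building on Salehkalaibar and Wigger [2], study multi-hop hypothesis testing under *expected*-rate constraints. A single flag switches the whole network off with probability $\varepsilon$. This multiplies the usable rate on the remaining event by $1/(1-\varepsilon)$ and defeats the strong converse.

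We use the same all-or-nothing multiplexing. But our model has no expected-cost constraint, and a memoryless channel cannot remember a flag. Both features have to be built from the transition law.

The destination sits behind a gate that opens when $A$ and $B$ present matching *passes* for their data. An argument with several copies of $A$ and $B$ bounds the information that any code sends through the gate on average. On the other hand, one matching pair of passes can be exchanged for arbitrarily many in succession. One correct guess therefore keeps the gate open for the entire block.

Several ingredients have precedents:

- An all-or-nothing non-signaling strategy appears in Holmgren and Yang's counterexample to three-player parallel repetition [12]. Their strategy acts on a whole block at once, whereas we need a fixed finite channel.
- Our copying argument follows the ideas of shareability [14] and inflation [15].
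- The passes use Popescu–Rohrlich parity constraints [13], arranged in the style of the covers of Hodkinson and Otto [16].
- The chain in Section 5 resembles Merkle–Damgård hashing.
- Channels gated by a game appear in [17].

All channels below are classical. We use only basic entropy inequalities, Fano's inequality, and the coding theorems for ordinary point-to-point and multiple-access channels [18].

## 2. The universal upper bounds

These arguments are standard. Take a length-$n$ code of rate $R$ and error at most $\varepsilon$. Repeated use of this code defines a memoryless channel, or a MAC, from the messages to their estimate. By Fano's inequality, its mutual information under independent uniform inputs is at least $(1-\varepsilon)nR-1$. The coding theorem gives
$$
C\ge(1-\varepsilon)R-1/n. \tag{1}
$$
Hence $C_\varepsilon\le C/(1-\varepsilon)$.

Now take a code that uses an extra symbol and has error at most $\delta$. For some $\sigma\in[m]$, the probability that the symbol is $\sigma$ and decoding is correct is at least $(1-\delta)/m$. Remove the link and let $B$ always act as though it received $\sigma$. Every run in which $A$ would have sent $\sigma$ keeps its probability. So (1) gives $C\ge(1-\delta)R/m-1/n$, and therefore $C^{[m]}\le mC$.

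## 3. Extendable boxes

Fix integers $k,\ell\ge2$. A **box** is a finite channel $P(a,b\mid u,v,s)$. It takes inputs $u,v,s$ from $A,B,S$ and gives outputs $a,b$ to $A,B$. Some inputs may be absent.

Call a box **extendable** if, for all inputs $(u_i)_{i\in[k]}$, $(v_j)_{j\in[\ell]}$ and $(s_{ij})$, there are jointly distributed $a_1,\dots,a_k,b_1,\dots,b_\ell$ such that
$$
(a_i,b_j)\text{ has law }P(\cdot,\cdot\mid u_i,v_j,s_{ij})\quad\text{for every }i,j .
$$

**Lemma 4 (composition).** Suppose $A,B,S$ hold data $u,v,s$ from finite sets and use finitely many extendable boxes in a fixed order. Each party computes its inputs from its own data and its own earlier outputs. Then the box that maps $(u,v,s)$ to the two lists of outputs is extendable.

*Proof.* Take copies $A_i,B_j,S_{ij}$ with data $u_i,v_j,s_{ij}$. At each step, every copy computes its input by the original rule. Draw all the outputs from an extension of the current box for these inputs.

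Given the past of all copies, the new outputs of $A_i,B_j$ have the law prescribed by the box. That law depends only on the data and past of $A_i,B_j,S_{ij}$. By induction, the output lists of $A_i,B_j$ have the required joint law. ∎

For a finite field $\mathbb F$, put $\Omega(\mathbb F)=\mathbb F^{k+1}\setminus\{0\}$. The box **Share** takes $s\in\mathbb F$ from $S$ and outputs a uniformly random pair $(x,y)\in\Omega(\mathbb F)^2$ with $x\cdot y=s$.

**Lemma 5.** Share is extendable.

*Proof.* The group $GL_{k+1}(\mathbb F)$ acts by $(x,y)\mapsto(Gx,G^{-\mathsf T}y)$, preserving inner products. It is transitive on the pairs of nonzero vectors with a given inner product $s$. To see this, regard $y$ as a linear functional.

- If $s\ne0$, take a basis consisting of $x$ and a basis of $\ker y$.
- If $s=0$, extend $x$ to a basis of $\ker y$ and add a vector on which $y$ equals $1$.

In this basis, the coordinates of $x$ and $y$ depend only on $s$.

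Given $(s_{ij})$, choose $G$ uniformly and set
$$
x_i=Ge_i,\qquad y_j=G^{-\mathsf T}(s_{1j},\dots,s_{kj},1)^{\mathsf T}.
$$
Then $x_i\cdot y_j=s_{ij}$, and $(x_i,y_j)$ is uniform on its orbit. ∎

## 4. Tokens

A **rectangle** in $\mathcal U\times\mathcal V$ is a set $\{u,u'\}\times\{v,v'\}$ with $u\ne u'$ and $v\ne v'$.

**Lemma 6.** Let $\mathcal U,\mathcal V$ be finite, and declare any family of rectangles *forbidden*. There exist

- a finite set of left tokens, each with a value in $\mathcal U$,
- a finite set of right tokens, each with a value in $\mathcal V$,
- a relation "matches" between left and right tokens, and
- distributions $T(u,v,c)$ on pairs of tokens, for $u\in\mathcal U$, $v\in\mathcal V$, $c\in\{0,1\}$,

with the following properties.

**(T1)** A pair drawn from $T(u,v,c)$ has values $u,v$. It matches if and only if $c=1$.

**(T2)** If each of two left tokens matches each of two right tokens, their values do not form a forbidden rectangle.

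**(T3)** Let $(u_i)_{i\in[k]}$, $(v_j)_{j\in[\ell]}$ and bits $(c_{ij})$ be given. Suppose that $\{u_i,u_{i'}\}\times\{v_j,v_{j'}\}$ is never a forbidden rectangle when $c_{ij}=c_{ij'}=c_{i'j}=c_{i'j'}=1$. Then there are jointly distributed tokens $a_i,b_j$ such that each $(a_i,b_j)$ has law $T(u_i,v_j,c_{ij})$.

*Proof.* A left *stub* is a pair $p=(u,\xi)\in\mathcal U\times\Omega(\mathbb F_2)$. A right stub is a pair $q=(v,\zeta)\in\mathcal V\times\Omega(\mathbb F_2)$. Their values are $u$ and $v$. Write $p\cdot q=\xi\cdot\zeta$.

Call a rectangle $Q$ of stubs *bad* if its values form a forbidden rectangle and all four of its inner products equal $1$. For each bad $Q$, fix a function $h_Q:Q\to\mathbb F_2$ that equals $1$ on exactly one of the four pairs.

A token is a stub together with a function from the set of all bad rectangles to $\mathbb F_2$. Its value is that of its stub. Tokens $(p,f)$ and $(q,f')$ match if $p\cdot q=1$ and
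$$
f(Q)+f'(Q)=h_Q(p,q)\quad\text{for every bad }Q\text{ containing }(p,q). \tag{2}
$$
To sample $T(u,v,c)$, draw $(\xi,\zeta)$ from Share over $\mathbb F_2$ with input $c$. Then draw $(f,f')$ uniformly subject to (2). Property (T1) is immediate.

If (T2) failed, the four stubs would form a bad rectangle $Q$. Adding the four equations (2) for this $Q$ would give $0=1$.

For (T3), use Lemma 5 to draw stubs $p_i=(u_i,\xi_i)$ and $q_j=(v_j,\zeta_j)$ with $p_i\cdot q_j=c_{ij}$ and with the correct pairwise laws. Condition on these stubs. We choose the bits $f_i(Q),f'_j(Q)$ independently for different bad $Q$.

Fix a bad $Q$. Call an index $i$ or $j$ *involved* if its stub is one of the four stubs of $Q$. By hypothesis, at most three of these four stubs were drawn. On the stubs of $Q$ that were drawn, consider the equations
$$
\phi(p)+\phi(q)=h_Q(p,q).
$$
They form a path with at most two edges, or there are none, so they have a solution $\phi$.

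Draw a uniform bit $w$. For involved indices, set $f_i(Q)=\phi(p_i)+w$ and $f'_j(Q)=\phi(q_j)+w$. Give all other indices independent uniform bits.

If $(p_i,q_j)\in Q$, the pair $(f_i(Q),f'_j(Q))$ is uniform on the two solutions of its equation. Otherwise at least one of $i,j$ is not involved, and the two bits are independent and uniform. This is exactly the conditional law in $T(u_i,v_j,c_{ij})$. ∎

## 5. From one pair of passes to many

Fix finite data alphabets $\mathcal X,\mathcal Y$. Put
$$
\mathcal U=[k]\times\mathcal X,\qquad\mathcal V=[\ell]\times\mathcal Y .
$$
We call the components in $[k]$ and $[\ell]$ *tags*. Apply Lemma 6 twice.

- **Passes** have values in $\mathcal U$ and $\mathcal V$. Every rectangle is forbidden.
- **Receipts** have values in $\mathcal U\times[k]$ and $\mathcal V\times[\ell]$. The rectangle $\{(u,\alpha),(u',\alpha')\}\times\{(v,\beta),(v',\beta')\}$ is forbidden exactly when
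$$
u\ne u',\quad v\ne v',\quad\text{and}\quad(\alpha=\alpha'\text{ or }\beta=\beta').
$$

We define two boxes.

**Issue.** The inputs are $u\in\mathcal U$ and $v\in\mathcal V$. The box draws $(\alpha,\beta)$ uniformly from $[k]\times[\ell]$. It outputs receipts with law $T_{\rm receipt}((u,\alpha),(v,\beta),1)$.

**Redeem.** Party $A$ inputs a receipt and a pass, with values $(u,\alpha)$ and $(\tilde\alpha,x)$. Party $B$ inputs a receipt and a pass, with values $(v,\beta)$ and $(\tilde\beta,y)$. Put $c=1$ if the receipts match, the passes match, $\tilde\alpha=\alpha$ and $\tilde\beta=\beta$. Otherwise put $c=0$. The box outputs passes with law $T_{\rm pass}(u,v,c)$.

Redeem is defined on all inputs, including tokens that the parties make up themselves.

**Lemma 7.** Issue and Redeem are extendable.

*Proof.* For Issue, let $(\alpha_i)$ and $(\beta_j)$ be independent uniform permutations of $[k]$ and $[\ell]$. Each $(\alpha_i,\beta_j)$ is uniform. Different copies have different tags, so their values form no forbidden rectangle. Conditionally on the tags, apply (T3) with all $c_{ij}=1$.

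For Redeem, take arbitrary inputs for the copies, and let $c_{ij}$ be the resulting bits. Suppose $c_{ij}=c_{ij'}=c_{i'j}=c_{i'j'}=1$, with $u_i\ne u_{i'}$ and $v_j\ne v_{j'}$. Property (T2) for receipts gives $\alpha_i\ne\alpha_{i'}$ and $\beta_j\ne\beta_{j'}$. The input passes carry these same tags, so their values form a rectangle. All four pairs of them match, which contradicts (T2) for passes.

Thus the hypothesis of (T3) holds for the output passes, and (T3) gives the extension. ∎

### The chain

Suppose $A$ holds $x_1,\dots,x_N$ and $B$ holds $y_1,\dots,y_N$. Let $x_{N+1}=x^*$ and $y_{N+1}=y^*$ be fixed symbols, and let $\alpha_0=\beta_0=1$. Write
$$
u_t=(\alpha_{t-1},x_t),\qquad v_t=(\beta_{t-1},y_t).
$$

**Forward sweep.** For $t=1,\dots,N$, apply Issue to $(u_t,v_t)$. This defines the tags $\alpha_t,\beta_t$ and gives matching receipts with values $(u_t,\alpha_t)$ and $(v_t,\beta_t)$. Whatever the data, $\alpha_N$ is uniform on $[k]$, and $A$ knows it.

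**Starting passes.** For each $\gamma\in[k]$, fix in advance a left pass $\pi^\gamma$ of value $(\gamma,x^*)$. Also fix right passes $\rho^{\gamma,\beta}$ of value $(\beta,y^*)$, for $\beta\in[\ell]$, that all match $\pi^\gamma$. Such passes exist by (T1) and (T3), applied with all left values equal to $(\gamma,x^*)$ and all $c_{ij}=1$.

**Backward sweep with guess $\gamma$.** Party $A$ starts with $\pi^{\alpha_N}$, and $B$ starts with $\rho^{\gamma,\beta_N}$. For $t=N,\dots,1$, they apply Redeem to their current passes and their $t$-th receipts. The outputs become their current passes.

**Lemma 8.** If $\gamma=\alpha_N$, the backward sweep produces matching passes with values $u_t,v_t$ for every $t\in[N]$.

*Proof.* The starting passes match and have values $u_{N+1},v_{N+1}$. Suppose the current passes match and have values $u_{t+1},v_{t+1}$. Their tags are $\alpha_t,\beta_t$, so Redeem with the $t$-th receipts has $c=1$. By (T1), its outputs match and have values $u_t,v_t$. ∎

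None of the boxes depends on $N$.

## 6. The networks and their codes

Fix positive integers $L,J,g$. Choose the data alphabets and a function $\Phi$ as follows.

| Network | $\mathcal X=\mathcal Y$ | $\Phi(x,y)$ |
|---|---|---|
| Two-relay | $\Omega(\mathbb F_{2^L})$ | $x\cdot y$ |
| MAC | $\{0,1\}^L$ | $(x,y)$ |

One channel use consists of the following components. They have separate inputs and operate independently.

**(a)** In the two-relay network only, there are $J$ Share boxes over $\mathbb F_{2^L}$.

**(b)** One box performs $J$ consecutive steps of the forward sweep. Each party inputs an initial tag and $J$ data symbols, and receives its $J$ receipts. This box is extendable by Lemmas 4 and 7.

**(c)** There are $g$ Redeem boxes.

**(d)** There is a deterministic **gate**. Party $A$ inputs $x\in\mathcal X$ and $g$ left passes. Party $B$ inputs $y\in\mathcal Y$ and $g$ right passes. *Lane $h$ is open* if the $h$-th passes match and their values have data components $x$ and $y$. The destination receives $Z=\Phi(x,y)$ if some lane is open, and an erasure $Z=\bot$ otherwise. The gate gives no output to $A$ or $B$.

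This defines a stationary memoryless network with finite alphabets. Put $L'=L$ for the two-relay network and $L'=2L$ for the MAC.

**Proposition 9.** Let $r$ be a positive integer. Then
$$
C_\varepsilon\ge\frac{L'}{r+1/J}\quad\text{if }gr\ge k(1-\varepsilon),
\qquad\qquad
C^{[m]}\ge\frac{L'}{r+1/J}\quad\text{if }mgr\ge k .
$$

*Proof.* Let $N$ be a multiple of $J$. In the MAC, the messages are the sequences $x^N$ and $y^N$. In the two-relay network, the message is $s^N\in\mathbb F_{2^L}^N$. The source sends it through (a), giving the relays $x^N,y^N$ with $x_t\cdot y_t=s_t$. In both cases, the values $\Phi(x_t,y_t)$ determine the messages.

The parties run the forward sweep through (b), one channel use behind (a). It ends after $N/J+1$ uses.

In the next $rN$ uses they run $gr$ backward sweeps through (c), $g$ at a time, reusing their stored receipts. After each step $t$, they submit $x_t,y_t$ and the $g$ new passes to the gate in the following use. The total length is $rN+N/J+2$. Other blocklengths are handled by padding with a bounded number of idle uses.

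Every unerased output for position $t$ equals $\Phi(x_t,y_t)$. By Lemma 8, decoding therefore succeeds if one of the guesses equals $\alpha_N$.

Without assistance, $B$ uses as many distinct guesses as possible. The success probability is at least $\min\{1,gr/k\}$ for every message.

With assistance, cover $[k]$ by $m$ sets of size at most $gr$. After the forward sweep, $A$ tells $B$ which set contains $\alpha_N$. Party $B$ guesses every element of that set, and the error probability is zero. ∎

## 7. Upper bounds on capacity

Consider an arbitrary code of length $n$. Its use of components (a)–(c) is a procedure of the kind in Lemma 4. The gate does not affect this procedure, because only $D$ sees its output and $D$ has no input.

We may therefore run copies $A_1,\dots,A_k$ and $B_1,\dots,B_\ell$, with any assignment of messages, so that each pair $(A_i,B_j)$ has the law of a real run. These copies are only a device for the proof.

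Let $x_{i,t}$ and $y_{j,t}$ be the data symbols that the copies submit to the gate at time $t$. Let $Z_{ij,t}$ be the gate output computed from the inputs of $A_i$ and $B_j$. We call $(i,j)$ an *edge*. By (T2), the following holds at every time:

> **(★)** If the same lane is open on $(i,j)$, $(i,j')$, $(i',j)$ and $(i',j')$, then $x_i=x_{i'}$ or $y_j=y_{j'}$.

### 7.1 The two-relay network

**Proposition 10.** Let $g=1$ and $\Delta=\ell+\binom k2$. Then
$$
C\le\frac{\Delta}{k\ell}\,L+\log(\Delta+1).
$$

*Proof.* We first count the possible arrays $(Z_{ij,t})_{i,j}$ at a fixed time. For each pair $(x,y)$ that occurs on an open edge, keep one open edge carrying that pair. The kept edges contain no four-cycle, since by (★) two edges of such a cycle would carry the same pair.

Let $d_j$ be the number of kept edges at $j$. Any two left indices have at most one common neighbor, so $\sum_j\binom{d_j}2\le\binom k2$. Since $d\le1+\binom d2$, at most $\Delta$ edges are kept. This is the usual Kővári–Sós–Turán count.

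The array thus contains at most $\Delta$ distinct symbols other than $\bot$. It can be described by a list of $\Delta$ field elements and, for each edge, either a position in the list or $\bot$. Hence
$$
H\big((Z_{ij,t})_{i,j}\big)\le\Delta L+k\ell\log(\Delta+1). \tag{3}
$$

Suppose the code has rate $R$ and error at most $\delta$. Give the source copies $S_{ij}$ independent uniform messages $M_{ij}$. Each $(M_{ij},Z_{ij}^n)$ has the law of a real run. Fano's inequality, independence of the messages, and (3) give
$$
\begin{aligned}
k\ell\big((1-\delta)nR-1\big)&\le\sum_{i,j}I(M_{ij};Z_{ij}^n)\\
&\le I\big((M_{ij})_{i,j};(Z_{ij}^n)_{i,j}\big)\\
&\le n\big(\Delta L+k\ell\log(\Delta+1)\big).
\end{aligned}
$$
Let $n\to\infty$ and then $\delta\to0$. ∎

**Proof of Theorem 1.** The upper bounds were proved in Section 2. Take $g=J=1$ and $k\ge4/\eta^2$. By Proposition 10, choosing first $\ell$ and then $L$ large gives
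$$
C\le(1+\eta/2)\,L/k .
$$

Let $p=1-\varepsilon$ or $p=1/m$, so that $p\ge\eta$. Proposition 9 with $r=\lceil kp\rceil$ shows that $C_\varepsilon$, respectively $C^{[m]}$, is at least
$$
\frac{L}{kp+2}\ \ge\ \Big(1-\frac2{kp}\Big)\frac L{kp}\ \ge\ \frac{1-\eta/2}{1+\eta/2}\cdot\frac Cp\ \ge\ (1-\eta)\frac Cp .
$$
Finally, $C\ge(1-\varepsilon)C_\varepsilon>0$. ∎

### 7.2 The MAC with generalized feedback

**Proposition 11.** Let $g=k-1$ and $\kappa=k\ell+k\log k+\ell\log\ell$. Then
$$
C\le\Big(2-\frac2{k(k-1)}+\frac{k^3}{\ell}\Big)L+2\kappa .
$$

*Proof.* Give the copies $A_i$ and $B_j$ independent uniform messages $M_i$ and $M'_j$. Write $M,M',Z^n$ for the variables of a real run. Call an edge *open* if some lane is open on it.

Let $\Pi_t$ record which edges are open at time $t$, which of the $x_{i,t}$ are equal, and which of the $y_{j,t}$ are equal. Then $H(\Pi_t)\le\kappa$. Define the following functions of $\Pi_t$:

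- $a_t$ is the fraction of triples $(i,i',j)$, with $i\ne i'$, for which $(i,j)$ is open and $x_{i,t}\ne x_{i',t}$;
- $d_{i,t}$ is the number of distinct symbols $y_{j,t}$ on open edges $(i,j)$;
- $b_t=\frac1{k\ell}\sum_i d_{i,t}$.

*First message.* Fix $i\ne i'$ and $j$. Given all messages, the law of $(x_{i'}^n,y_j^n)$ depends only on $(M_{i'},M'_j)$. So this pair is independent of $M_i$.

The sequence $Z_{ij}^n$ is determined by this pair, by $\Pi^n$, and by the symbols $x_{i,t}$ at those times when $(i,j)$ is open and $x_{i,t}\ne x_{i',t}$. Each such symbol has $L$ bits, and $\Pi^n$ determines the times. Averaging over the triples gives
$$
I(M;Z^n)\le n\kappa+L\sum_t\mathbb E\,a_t . \tag{4}
$$

*Second message.* Fix $i$. Given all messages, the law of $x_i^n$ is a function of $(M_i,M'_1)$, and also a function of $(M_i,M'_2)$. It is therefore a function of $M_i$ alone. So $x_i^n$ is independent of $(M'_1,\dots,M'_\ell)$.

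The row $(Z_{ij}^n)_j$ is determined by $x_i^n$, by $\Pi^n$, and by $d_{i,t}$ symbols of $L$ bits at each time $t$. Since the $M'_j$ are independent,
$$
\ell\,I(M';Z^n)\le I\big((M'_j)_j;(Z_{ij}^n)_j\big)\le n\kappa+L\sum_t\mathbb E\,d_{i,t}.
$$
Averaging over $i$ gives
$$
I(M';Z^n)\le n\kappa+L\sum_t\mathbb E\,b_t . \tag{5}
$$

*A pointwise bound.* We claim that always
$$
a_t+b_t\le2-\frac2{k(k-1)}+\frac{k^3}\ell . \tag{6}
$$
If two of the $x_{i,t}$ coincide, then $a_t\le1-\frac2{k(k-1)}$ and $b_t\le1$, which gives (6).

Suppose instead that they are all distinct. Fix a lane and a pair $i\ne i'$. By (★), all $j$ for which this lane is open on both $(i,j)$ and $(i',j)$ have the same symbol $y_{j,t}$. Call the symbols that arise in this way *special*. There are at most $g\binom k2\le k^3$ of them.

Let $\theta$ be the fraction of indices $j$ with a special symbol. At any other $j$, each lane is open on at most one edge, so at most $g$ edges are open. Hence
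$$
a_t\le\theta+(1-\theta)\frac gk,\qquad b_t\le\frac{k^3}\ell+(1-\theta)\frac gk .
$$
Since $2g/k=2-2/k\ge1$, the sum is at most $2-2/k+k^3/\ell$. This implies (6).

Add (4) and (5), use (6), and apply Fano's inequality to each message. ∎

**Proof of Theorem 2.** Take $k\ge\max\{2,1/\varepsilon\}$ and $g=k-1$. Proposition 9 with $r=1$ gives $C_\varepsilon\ge2LJ/(J+1)$. This exceeds the bound of Proposition 11 if we choose first $\ell$ and $J$, and then $L$, large enough. Here we use that $\kappa$ does not depend on $L$.

For $k=2$ and $g=1$, the two propositions give
$$
C\le(1+8/\ell)L+2\kappa,\qquad \min\{C_{1/2},C^{[2]}\}\ge\frac{2LJ}{J+1}.
$$
The same order of choices makes the ratio of these bounds arbitrarily close to $2$. Positivity of $C$ follows from (1). ∎

## 8. Proof of Corollary 3

Take the two-relay network with $k=\ell=2$, $g=1$, $L=16$ and $J=15$. Proposition 10 gives $C\le\frac34\cdot16+2=14$. Proposition 9 with $r=1$ gives $C_{1/2}\ge15$ and $C^{[2]}\ge15$.

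The weakest strong converse property in [6] says that $C_\varepsilon=C$ for all $\varepsilon\in(0,1)$. It fails here.

The weakest edge removal property in [6], called *extremely weak*, says that a bounded number of bits, sent through a helper connected to all nodes, does not change the capacity. In that model the bits are scheduled evenly over the block. With 30 bits, the relays wait at most $n/30+O(1)$ uses after the forward sweep for a scheduled bit, and use it to send $\alpha_N$. They achieve rate $15\cdot\frac{29}{30}>14$ with zero error. So this property fails too, as do all the stronger ones.

Finally, add a binary erasure channel from $A$ to $B$ that delivers its input with probability $\delta$. The alphabets do not depend on $\delta$, and the transition law is continuous in $\delta$. At $\delta=0$ the capacity is at most $14$. For every $\delta>0$, relay $A$ can convey $\alpha_N$ with vanishing error by repeating it $\lceil\sqrt n\rceil$ times, so the capacity is at least $15$. Capacity is therefore discontinuous both in the transition law and in the capacity $\delta$ of this link. ∎

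## 9. Scope

The converses above hold for average error, and the codes meet their error bounds for every message. The theorems therefore also hold for maximal error.

The alphabets are very large. The construction needs a noisy component in which two nodes both transmit and receive. It does not decide edge removal for directed networks of noiseless links, or the strong converse for the classical one-relay and interference channels.

## References

1. M. Hamad, M. Wigger, M. Sarkiss, "Multi-hop network with multiple decision centers under expected-rate constraints," arXiv:2208.14243.
2. S. Salehkalaibar, M. Wigger, "Distributed hypothesis testing with variable-length coding," *IEEE J. Sel. Areas Inf. Theory*, 2020.
3. J. Wolfowitz, "The coding of messages subject to chance errors," *Illinois J. Math.*, 1957.
4. G. Dueck, "The strong converse of the coding theorem for the multiple-access channel," *J. Combin. Inform. System Sci.*, 1981; R. Ahlswede, "An elementary proof of the strong converse theorem for the multiple-access channel," ibid., 1982.
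5. S. L. Fong, V. Y. F. Tan, "Strong converse theorems for discrete memoryless networks with tight cut-set bound," *ISIT*, 2017.
6. O. Kosut, J. Kliewer, "Strong converses are just edge removal properties," arXiv:1706.08172.
7. T. Ho, M. Effros, S. Jalali, "On equivalence between network topologies," *Allerton Conference*, 2010.
8. P. Noorzad, M. Effros, M. Langberg, "Can negligible cooperation increase network reliability?" arXiv:1601.05769.
9. P. Noorzad, M. Langberg, M. Effros, "Negligible cooperation: contrasting the maximal- and average-error cases," arXiv:1911.10449.
10. M. Langberg, M. Effros, "Edge removal in undirected networks," arXiv:2005.10315.
11. H.-C. Cheng, M. Tomamichel, "No information transmission through quantum channels above capacity," arXiv:2609.08998; S. Beigi, M. Tomamichel, "Strong converses for quantum channel capacities from blowing-up lemmata," arXiv:2609.11771.
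12. J. Holmgren, L. Yang, "The parallel repetition of non-signaling games: counterexamples and dichotomy," *STOC*, 2019.
13. S. Popescu, D. Rohrlich, "Quantum nonlocality as an axiom," *Found. Phys.*, 1994.
14. Ll. Masanes, A. Acín, N. Gisin, "General properties of nonsignaling theories," *Phys. Rev. A*, 2006.
15. E. Wolfe, R. W. Spekkens, T. Fritz, "The inflation technique for causal inference with latent variables," *J. Causal Inference*, 2019.
16. I. Hodkinson, M. Otto, "Finite conformal hypergraph covers and Gaifman cliques in finite structures," *Bull. Symbolic Logic*, 2003.
17. F. Leditzky, M. A. Alhejji, J. Levin, G. Smith, "Playing games with multiple access channels," *Nature Communications*, 2020.
18. A. El Gamal, Y.-H. Kim, *Network Information Theory*, Cambridge University Press, 2011.
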